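\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\bL}{\mathbf L}
\newcommand{\sA}{\mathscr A}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sP}{\mathscr P}
\newcommand{\sR}{\mathscr R}
\newcommand{\sT}{\mathscr T}
\newcommand{\sX}{\mathscr X}
\newcommand{\dist}{\operatorname{dist}}
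\newcommand{\eps}{\varepsilon}

\title{\bf Percolation of the random current in the ordered phase of the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a single sourceless random current on $\Z^d$, $d\geq 3$, has an infinite cluster whenever the associated Ising model is below its critical temperature. Together with known results, this shows that the two models have the same critical point in every dimension, and answers a question of Duminil-Copin. More generally, we prove that the loop $O(1)$ model of a supercritical Ising model percolates once an arbitrarily small density of independent edges is added to it. The proof is based on a two-ghost inequality, and uses neither positive association of the current nor monotonicity in the temperature.
\end{abstract}

\tableofcontents

\section{Introduction}

The Ising model on $\Z^d$, $d\geq2$, has a spontaneous magnetization precisely when its inverse temperature $\beta$ exceeds a critical value $\beta_c\in(0,\infty)$. Much of what is known about this transition was found by rewriting spin correlations as connection probabilities in a random graph. One such graph is the FK-Ising model. Another is the \emph{random current}, which goes back to Griffiths, Hurst, and Sherman \cite{GHS} and to Aizenman \cite{Aiz}, and which underlies the proofs that the transition is continuous on $\Z^3$ \cite{ADS} and on nonamenable groups \cite{H23}.

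The FK-Ising model percolates exactly when $\beta>\beta_c$, and so does the union of two independent random currents \cite{ADS}. A single current is sparser than either, and no formula is known that expresses its connection probabilities as spin correlations. Duminil-Copin \cite{DC} asked whether it nevertheless has the same percolation threshold. We show that it does.

\begin{thm}\label{thm:simple}
Let $d\geq 3$. The sourceless random current on $\Z^d$ at inverse temperature $\beta$ almost surely has an infinite cluster if $\beta>\beta_c$, and almost surely has none if $\beta\leq\beta_c$.
\end{thm}

The assertion for $\beta\leq\beta_c$ was known, as was the whole statement for $d=2$ \cite{GMM}. For $d\geq3$ the best previous results that we know of are due to Hansen, Kj{\ae}r, and Klausen \cite{HKK}. They proved that for $\beta>\beta_c$ connection probabilities decay at most polynomially and the expected cluster size is infinite. Their results left open whether the current could behave like a critical model over a whole interval of temperatures.

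Parts of our argument resemble the method by which Hutchcroft \cite{H23} controlled random currents on nonamenable graphs. He treats the current as Bernoulli percolation in a random environment, bounds the probability that an edge separates two large clusters by a \emph{two-ghost inequality}, transfers this bound to distant vertices by surgery, and averages over random translates where one would normally use the FKG inequality. In \cite{H23} this rules out infinite clusters at criticality. Here we combine an integrated bound on a version of his two-ghost event with the parity constraint on currents in order to construct an infinite cluster.

\subsection{Definitions and statement of results}

Distances and diameters in $\Z^d$ are measured in the supremum norm $|\cdot|$ unless stated otherwise. We write $\Lambda_n(x)=\{y:|y-x|\leq n\}$ and $\partial\Lambda_n(x)=\{y:|y-x|=n\}$, omitting $x$ when it is the origin. For $W\subseteq\Z^d$, let $E(W)$ be the set of nearest-neighbour edges with both endpoints in $W$. We identify subgraphs with their edge sets, and add them modulo $2$. A subgraph is \textbf{even} if all of its degrees are even. A \textbf{plaquette} is the set of four edges around a unit square.

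Let $G\subseteq\Z^d$ be finite and let $\beta>0$. The \textbf{sourceless random current} on $G$ is the random function $\mathbf n:E(G)\to\{0,1,\ldots\}$ whose law is proportional to
\[
\mathbf 1\bigl(\{e:\mathbf n_e\text{ is odd}\}\text{ is an even subgraph}\bigr)\prod_{e}\frac{\beta^{\mathbf n_e}}{\mathbf n_e!}.
\]
Its clusters are those of $\{e:\mathbf n_e>0\}$. The set $\eta$ of edges on which $\mathbf n$ is odd is distributed according to the \textbf{loop $O(1)$ measure} $\bL_G$, which gives each even subgraph a probability proportional to $(\tanh\beta)^{|\eta|}$. Both measures converge weakly as $G\uparrow\Z^d$, and the limits are invariant under all automorphisms of the lattice \cite{ADS}. Wired boundary conditions give the same limits, by \cite{Rao} and \cite[Section 4.1]{H23}.

From now on $\eta$ has the limiting law $\bL_{\Z^d}$. Let $(U_e)$ be independent uniform $[0,1]$ labels on the edges, independent of $\eta$, and define the \textbf{sprinkled loop model}
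\[
\xi_t=\eta\cup\{e:U_e\leq t\},\qquad t\in[0,1].
\]
Given $\eta$, the current is positive on each remaining edge independently with probability $1-1/\cosh\beta$. Its clusters are therefore those of $\xi_t$ at $t=1-1/\cosh\beta$. We prove that any positive amount of sprinkling is enough.

\begin{thm}\label{thm:main}
Let $d\geq3$, $\beta>\beta_c$, and $t>0$. Then $\xi_t$ has exactly one infinite cluster almost surely.
\end{thm}

\subsection{Overview of previous work}

Lupu and Werner \cite{LW} showed that the FK-Ising model is obtained from the current by adding independent edges. Hence the current does not percolate when $\beta\leq\beta_c$. It does percolate for large $\beta$, since it dominates a Bernoulli percolation of high density. The standard tools for closing the gap between two such regimes are not available here: on general graphs, currents and the loop $O(1)$ model lack the monotonicity properties of the FK-Ising model \cite{Kla}.

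On $\Z^2$, the configuration $\eta$ consists of the domain walls of the dual Ising model. Garet, Marchand, and Marcovici \cite{GMM} used this to show that $\eta$ itself percolates when $\beta>\beta_c$. In higher dimensions, Hansen, Kj{\ae}r, and Klausen \cite{HKK} proved that $\eta$ percolates for large $\beta$. Their bounds for all $\beta>\beta_c$ rest on the observation that a long cycle of the FK-Ising configuration can be added to $\eta$ without changing its law. This observation is also essential for us. Uniqueness and mixing of the supercritical measures were recently established by Hansen and Klausen \cite{HK}.

\subsection{Overview of the proof}

We argue by contradiction, and suppose that $\xi_t$ has only finite clusters for some $t>0$. Colour each vertex green with probability $h=r^{-9/4}$, where $r$ is large. The proof combines three facts.

\begin{enumerate}
\item We can add to $\eta$ a slightly deformed copy of any finite cycle without changing its law. If we add an infinite ray instead, then parity forces the resulting configuration to contain an infinite path (Section \ref{sec:background}).
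\item For a typical $t$, the probability that two different green clusters come close to a given vertex is at most $hr^{o(1)}$ (Section \ref{sec:ghost}). The boundary of a square of side $r$ is a sum of $r^2\ll1/h$ plaquettes. Adding these one at a time, we find that adding the whole cycle is unlikely to change which green vertices are connected to which.
\item With very high probability, every path of $\eta$ of diameter $r$ in a box of comparable size is connected in $\xi_t$ to a green vertex (Sections \ref{subsec:large} and \ref{subsec:accretion}). This requires $1/h\ll r^d$, which is compatible with the previous condition because $d\geq3$.
\end{enumerate}

Away from its endpoint, a ray looks locally like a piece of a finite cycle. Every stretch of the infinite path in the first item therefore selects a class of connected green vertices, and hence a cluster of the original configuration $\xi_t$. We show in Section \ref{subsec:mainproof} that all distant stretches select the same cluster, which must then be infinite.

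Throughout, $d\geq3$ and $\beta>\beta_c$ are fixed, and $c,C$ denote positive constants that may change from line to line. We put $\ell(r)=\lceil(\log r)^2\rceil$, and call a quantity \textbf{negligible} if it is $O(r^{-A})$ for every $A$ as $r\to\infty$. We write $K_x$ for the vertex set of the cluster of $x$ in $\xi_t$, and set
\[
\theta_n(t)=\P(K_0\cap\partial\Lambda_n\neq\emptyset).
\]

\section{Background}\label{sec:background}

\subsection{The FK-Ising model and uniform even subgraphs}

Let $\phi^0_G$ and $\phi^1_G$ be the free and wired random cluster measures on $G$ with $q=2$ and $p=1-e^{-2\beta}$, and let $\phi$ be the limit of the free measures. We use two facts about the supercritical phase. The first is due to Pisztora \cite{Pis}, whose hypothesis was verified for all $\beta>\beta_c$ by Bodineau \cite{Bod}. The second is due to Duminil-Copin, Goswami, and Raoufi \cite{DGR}.

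\begin{thm}\label{thm:FK}
The following hold for every $n\geq1$.
\begin{enumerate}
\item With $\phi$-probability at least $1-Ce^{-cn}$, the configuration in $\Lambda_n$ has a cluster that meets every face of $\Lambda_n$, and has no other cluster of diameter at least $n/10$.
\item $\phi^1_{\Lambda_n}(e\text{ is open})-\phi^0_{\Lambda_n}(e\text{ is open})\leq Ce^{-cn}$ for each edge $e$ at the origin.
\end{enumerate}
\end{thm}

If $\omega$ has law $\phi^0_G$, then a uniformly chosen even subgraph of $\omega$ has law $\bL_G$ \cite{GJ}. Taking a subsequential limit of these couplings, we may couple $\eta$ with a configuration $\omega$ of law $\phi$. For each finite even subgraph $\zeta$, consider the map that adds $\zeta$ to $\eta$ if $\zeta\subseteq\omega$ and does nothing otherwise. It is continuous and preserves the finite-volume couplings, so it preserves the limit. Thus, almost surely, the conditional law of $\eta$ given $\omega$ is invariant under the addition of every finite even subgraph of $\omega$. We take the labels $U$ to be independent of $(\omega,\eta)$.

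\subsection{Inserting cycles and rays}

Let $\mathcal C$ be the unique infinite cluster of $\omega$, and for each $x\in\Z^d$ let $o_x$ be a vertex of $\mathcal C$ closest to $x$. For each lattice edge $e=xy$ we choose an $\omega$-open self-avoiding path $\iota(e)$ from $o_x$ to $o_y$. If $e$ is an open edge of $\mathcal C$ we take $\iota(e)=\{e\}$. Otherwise we take a path that minimizes the largest value of $\max\{|v-x|,|v-y|\}$ over its vertices $v$. Ties are broken by a fixed rule. Let $\varrho_x$ be the least $k\geq1$ such that $\Lambda_k(x)$ contains $o_x$, contains $\iota(e)$ for every edge $e$ at $x$, and contains the $\omega$-cluster of $x$ if this cluster is finite.

\begin{lemma}\label{lem:radius}
$\P(\varrho_x>k)\leq Ce^{-ck}$ for all $x\in\Z^d$ and $k\geq1$.
\end{lemma}

\begin{proof}
We take $x=0$, the argument being the same at every vertex. Let $m\geq3$. With probability at least $1-Ce^{-cm}$, the event in the first part of Theorem \ref{thm:FK} holds for all $n\geq m$. In that case the distinguished clusters $C_n\subseteq\Lambda_n$ are nested, so they are contained in $\mathcal C$. In particular, $o_y\in\Lambda_{m+2}$ whenever $|y|\leq1$. Every vertex of $\Lambda_{m+2}$ that is connected to $\partial\Lambda_{2m}$ belongs to $C_{2m}$. It follows that these vertices $o_y$ are connected to each other inside $\Lambda_{2m}$, and that the cluster of the origin is either infinite or contained in $\Lambda_{2m}$. Hence $\varrho_0\leq2m+1$.
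\end{proof}

Extend $\iota$ linearly to sets of edges. If $\gamma$ is a deterministic finite even subgraph of $\Z^d$, then $\iota(\gamma)$ is a finite even subgraph of $\omega$ and is determined by $\omega$. Setting
\[
\eta^\gamma=\eta+\iota(\gamma)\qquad\text{and}\qquad\xi_t^\gamma=\eta^\gamma\cup\{e:U_e\leq t\},
\]
we conclude that
\begin{equation}\label{eq:invariance}
(\eta^\gamma,U)\text{ has the same law as }(\eta,U).
\end{equation}

Now let $\Gamma$ be the set of edges of the ray $\{(n,0,\ldots,0):n\geq0\}$. By Lemma \ref{lem:radius} and Borel--Cantelli, the sum defining $\iota(\Gamma)$ is locally finite. The subgraph
\[
\eta^*=\eta+\iota(\Gamma)
\]
has exactly one vertex of odd degree, namely $o_0$. A finite graph has an even number of such vertices, so $\eta^*$ contains an infinite self-avoiding path $\pi$ starting at $o_0$.

We compare $\eta^*$ with the configurations $\eta^\gamma$ as follows. Let $r$ be large enough that $\ell(r)<r$, and let $\sR_r$ be the event that $\varrho_x\leq\ell(r)$ for all $x\in\Lambda_{200r}$ and $\varrho_x\leq|x|/2$ for all other $x$. By Lemma \ref{lem:radius}, $\P(\sR_r^c)$ is negligible. On $\sR_r$ we have for all $y\in\Lambda_{20r}$ that
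\begin{equation}\label{eq:agree}
\gamma=\Gamma\text{ on }E(\Lambda_{3r}(y))\quad\Longrightarrow\quad\eta^\gamma=\eta^*\text{ on }E(\Lambda_{2r}(y)).
\end{equation}
Indeed, each edge $e$ of $\gamma+\Gamma$ then has an endpoint $x\notin\Lambda_{3r}(y)$, and $\iota(e)$ lies in $\Lambda_{\varrho_x}(x)$, which is disjoint from $\Lambda_{2r}(y)$.

Let $A_r=\{y:10r\leq|y|\leq20r\}$, and let $\square_r$ be the perimeter of the rectangle $[-100r,100r]\times[0,100r]\times\{0\}^{d-2}$. If $y\in A_r$ then the box $\Lambda_{6r}(y)$ does not contain the origin, so it meets at most one half of the first coordinate axis. Consequently,
\begin{equation}\label{eq:charts}
\text{for each $y\in A_r$, one of $\emptyset$ and $\square_r$ agrees with $\Gamma$ on $E(\Lambda_{6r}(y))$.}
\end{equation}
These observations give a short proof of a polynomial lower bound of the type established in \cite{HKK}.

\begin{lemma}\label{lem:polynomial}
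$\theta_r(0)\geq cr^{1-d}$ for every $r\geq1$.
\end{lemma}

\begin{proof}
Since $\theta_r$ is decreasing in $r$, we may take $r$ large. On $\sR_r$ the path $\pi$ visits some $y\in\partial\Lambda_{10r}$. By \eqref{eq:agree} and \eqref{eq:charts}, this $y$ is connected to $\partial\Lambda_r(y)$ in $\eta$ or in $\eta^{\square_r}$. It follows from \eqref{eq:invariance} that $\P(\sR_r)\leq2|\partial\Lambda_{10r}|\,\theta_r(0)$.
\end{proof}

\subsection{Local approximation of the loop $O(1)$ model}

We next approximate $\eta$ by a finite-range function of independent random variables. Related codings appear in \cite{HS,ARS}, and related mixing estimates in \cite{HK}. We give a proof because we need the estimate for sets of arbitrary shape.

\begin{lemma}\label{lem:approx}
For each $\ell\geq10$ there are independent random variables $(Y_x)_{x\in\Z^d}$ and a random subgraph $\tilde\eta$ with the following properties. The state of an edge in $\tilde\eta$ is determined by the variables $Y_x$ with $x$ within distance $\ell$ of both its endpoints. If $W$ is finite and $G$ is either $\Z^d$ or a finite set containing every vertex within distance $\ell$ of $W$, then the laws of $\tilde\eta$ and of a sample of $\bL_G$, restricted to $E(W)$, are at total variation distance at most $C|W|e^{-c\ell}$.
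\end{lemma}

\begin{proof}
It suffices to treat finite $G$. Let $k=\lfloor\ell/10\rfloor$. Give each edge an independent Poisson process of update times in $(-\infty,0]$ with uniform marks, and use these to run the monotone heat-bath dynamics from time $-\infty$, as in \cite{HJL}. For each finite $H$ this produces samples $\omega^0_H$ and $\omega^1_H$ of $\phi^0_H$ and $\phi^1_H$ that depend only on the updates in $E(H)$. The samples $\omega^0_H$ increase with $H$ to a sample $\omega$ of $\phi$. If $\Lambda\subseteq H$ is a box then $\omega^0_\Lambda\leq\omega^0_H\leq\omega^1_\Lambda$ on $E(\Lambda)$.

For an edge $e$ with lexicographically smaller endpoint $x$, put $\tilde\omega(e)=\omega^0_{\Lambda_k(x)}(e)$, and call $e$ \emph{settled} if this equals $\omega^1_{\Lambda_k(x)}(e)$. Using one more independent uniform variable at each vertex $x$, let $\zeta_x$ be a uniform even subgraph of $\tilde\omega\cap E(\Lambda_{2k}(x))$, and set $\tilde\eta=\sum_x\zeta_x$. Let $Y_x$ consist of the extra variable at $x$ and the updates of the edges whose smaller endpoint is $x$. Then $\tilde\eta$ has the required range.

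Define $\iota$ and $\varrho$ in terms of $\omega$. Let $\sH$ be the event that every edge within distance $5k$ of $W$ is settled and that $\varrho_x\leq\max\{k,\dist(x,W)/2\}$ for every $x$. Theorem \ref{thm:FK} and Lemma \ref{lem:radius} give $\P(\sH^c)\leq C|W|e^{-c\ell}$. On $\sH$, the configurations $\omega$, $\tilde\omega$, and $\omega^0_G$ coincide within distance $5k$ of $W$.

Let $\mathcal Z$ be the span of those even subgraphs of $\omega$ that lie in a box of radius $2k$. A sum of independent uniform elements of subspaces is uniform on their span. Thus, given updates for which $\sH$ holds, the restriction of $\tilde\eta$ to $E(W)$ is uniform on the space of restrictions of elements of $\mathcal Z$. A uniform even subgraph of $\omega^0_G$ has law $\bL_G$, so it remains to show that the even subgraphs of $\omega_G^0$ have the same space of restrictions. One inclusion holds because every generator of $\mathcal Z$ that meets $E(W)$ is contained in $\omega_G^0$.

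For the other, let $\zeta$ be an even subgraph of $\omega_G^0$, and call a vertex \emph{near} if it is within distance $2k$ of $W$. A finite $\omega$-cluster containing a near vertex lies in a box of radius $k$ and is also a cluster of $\omega_G^0$. The part of $\zeta$ in such a cluster therefore belongs to $\mathcal Z$, and we may assume that all these parts are empty. An edge $e\in\zeta$ with two near endpoints is now an open edge of $\mathcal C$, so that $\iota(e)=\{e\}$. For any other edge of $\zeta$, both $\{e\}$ and $\iota(e)$ are disjoint from $E(W)$. Hence $\zeta=\iota(\zeta)$ on $E(W)$. Finally, write $\zeta$ as a finite sum of plaquettes $P$. If $P$ has a near vertex $x$, then $\iota(P)$ lies in $\Lambda_{k+1}(x)$ and belongs to $\mathcal Z$. Otherwise $\iota(P)$ is disjoint from $E(W)$. Thus $\zeta$ agrees on $E(W)$ with an element of $\mathcal Z$.
\end{proof}

\begin{corollary}\label{cor:fresh}
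Let $K$ and $W$ be finite sets with $\dist(K,W)>\ell\geq10$. Let $\sX$ be an event of positive probability that is determined by $\eta$ and $U$ on the edges touching $K$, and on which no edge of $\eta$ joins $K$ to its complement. Then conditioning on $\sX$ changes the law of $\xi_t\cap E(W)$ by at most $C|W|e^{-c\ell}$ in total variation.
\end{corollary}

\begin{proof}
Under $\bL_{\Lambda_N}$, the parity constraints in $K$ and in $\Lambda_N\setminus K$ decouple on $\sX$. The conditional law of the configuration on $\Lambda_N\setminus K$ is therefore $\bL_{\Lambda_N\setminus K}$. Apply Lemma \ref{lem:approx} with $G=\Lambda_N\setminus K$ and with $G=\Z^d$, and let $N\to\infty$. The labels of edges not touching $K$ are independent of $\eta$ and $\sX$.
\end{proof}

\section{Two-ghost estimates without FKG}\label{sec:ghost}

\subsection{An integrated two-ghost inequality}

A \textbf{ghost field of density $h$} is a random set $\cG\subseteq\Z^d$ that contains each vertex independently with probability $h$ and is independent of $(\omega,\eta,U)$. The vertices of $\cG$ are \textbf{green}, and so is every cluster that contains one. Let $\sT_t(a,b)$ be the event that $a$ and $b$ lie in distinct green clusters of $\xi_t$.

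The two-ghost inequality of \cite{H20,H23}, which descends from the work of Aizenman, Kesten, and Newman \cite{AKN}, bounds the probability of such an event for neighbouring vertices by a multiple of $\sqrt h$. We need an exponent greater than $2/d$, and obtain the exponent $1$ by averaging over $t$. Bounding the number of mergers of large clusters in this way is a familiar device; compare \cite{ABS}.

\begin{lemma}\label{lem:twoghost}
If $u$ and $v$ are neighbours then $\int_0^1\P(\sT_t(u,v))\,dt\leq h$.
\end{lemma}

\begin{proof}
Let $M_t$ be the number of green clusters of the restriction of $\xi_t$ to $\Lambda_N$, and let $\sT^N_t(e)$ be the event that the endpoints of $e$ lie in two different such clusters. Opening $e$ decreases $M_t$ by one on this event and leaves it unchanged otherwise. Russo's formula, applied conditionally on $\eta$ and $\cG$, gives
\[
\sum_{e\in E(\Lambda_N)}\int_0^1\P(\sT_t^N(e))\,dt\leq\E M_0\leq h|\Lambda_N|.
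\]
Let $\sT_{t,m}(u,v)$ be the event that $\sT_t(u,v)$ holds and both $u$ and $v$ are connected to green vertices inside $\Lambda_m(u)$. It implies $\sT_t^N(uv)$ whenever $\Lambda_m(u)\subseteq\Lambda_N$. Dividing by $|\Lambda_N|$ and letting $N\to\infty$, we obtain $\int_0^1\P(\sT_{t,m}(u,v))\,dt\leq h$ by translation invariance. Now let $m\to\infty$.
\end{proof}

\subsection{Surgery at quasi-polynomial cost}

For the remainder of the proof we make the following assumption, which we will eventually contradict:
\begin{equation}\label{eq:F}
\text{there is $\tau\in(0,1/4)$ such that $\xi_{4\tau}$ almost surely has no infinite cluster.}\tag{F}
\end{equation}
Constants and $o(1)$ terms may depend on $\tau$, but are uniform over $t\in[\tau,4\tau]$.

We need to pass from two clusters at distance $\ell$ to two adjacent clusters. Opening a geodesic costs $e^{C\ell}$, which is too much at the logarithmic distances arising from Lemma \ref{lem:approx}. We lower the cost by using the long paths that are already present in $\eta$. The argument is in the spirit of Cerf's two-arm estimate \cite{Cerf} and of the bridging lemma of \cite{DGRS}.

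Let $\sD_s$ be the event that the cluster of the origin in $\eta$ has diameter at least $s$. Besides $\sT_t(a,b)$, we consider the event
\[
\sP_t(a,b)=\sD_s\cap\{a\in K_0,\ K_0\text{ is not green},\ K_b\text{ is green}\}.
\]

\begin{prop}\label{prop:surgery}
Assume \eqref{eq:F}. Let $\cG$ be either a deterministic set or a ghost field, let $s\geq0$ and $t\in[\tau,4\tau]$, and let $\sE$ stand for either $\sT_t$ or $\sP_t$. If $\ell\geq2$ and $|a-b|\leq\ell$ then
\[
\P(\sE(a,b))\leq e^{C(\log\ell)^2}\sum_{u\sim v\in\Lambda_{C\ell}(a)}\P(\sE(u,v)),
\]
where the sum is over ordered pairs of neighbours and $C$ does not depend on $\cG$ or $s$.
\end{prop}

\begin{proof}
By conditioning, we may take $\cG$ to be deterministic. Let $D=\|a-b\|_2$, and suppose that $D>1$. We claim that there is a deterministic vertex $y$ with $\|y-a\|_2,\|y-b\|_2\leq(1-c)D$ such that
\begin{equation}\label{eq:step}
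\P(\sE(a,b))\leq(2D)^C\Bigl[\P(\sE(y,b))+\P(\sE(a,y))+\sum_{u\sim v\in\Lambda_D(a)}\P(\sE(u,v))\Bigr].
\end{equation}
Applying \eqref{eq:step} recursively, we are left with pairs of neighbours after $O(\log2D)$ generations. All the vertices involved lie in $\Lambda_{CD}(a)$, since the distances decrease geometrically. The claim therefore implies the proposition.

First suppose that $D$ exceeds a large constant, and let $m=\lfloor D/d^2\rfloor$. By Lemma \ref{lem:polynomial} there is $z\in\partial\Lambda_m$ that is connected to the origin inside $\Lambda_m$ with probability at least $cm^{-2d}$. Permuting the coordinates of $z$ and changing their signs, we may arrange that $z\cdot(b-a)\geq mD/\sqrt d$. Put $y=a+z$. Since $\|z\|_2^2\leq dm^2\leq mD/d$, we have $\|y-a\|_2\leq D/2$ and $\|y-b\|_2^2\leq D^2-mD/\sqrt d$, as required.

Let $K=K_a\cup K_b$, which is finite by \eqref{eq:F}. Let $\sJ$ be the event that either $y\in K$, or there is an edge $uv\in E(\Lambda_D(a))$ with $u\in K$ and $v\in K_y$. Condition on $K_a$, on $K_b$, and on the states in $\eta$ and $\xi_t$ of the edges touching $K$. This information determines whether $\sE(a,b)$ holds. We show that $\sJ$ has conditional probability at least $D^{-C}$.

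Let $w=\lceil C_1\log D\rceil$, let $K^+$ be the set of vertices within distance $w$ of $K$, and let $W=\Lambda_m(a)\setminus K^+$. If $y\in K^+\setminus K$, take a lattice path of length at most $dw$ from $y$ to $K$ and stop it just before it enters $K$. All of its labels are at most $t$ with probability at least $\tau^{dw}$, and $\sJ$ then holds.

Suppose instead that $y\in W$. An open path from $y$ to $a$ in $\Lambda_m(a)$ begins with an open path in $W$ from $y$ to a vertex $y'$ adjacent to $K^+$. Regarding $K$ as a fixed set, the existence of a path of the latter kind is an event that depends only on $E(W)$ and has unconditional probability at least $cm^{-2d}$. By Corollary \ref{cor:fresh}, its conditional probability is at least
\[
cm^{-2d}-Cm^de^{-cw}\geq\tfrac12cm^{-2d},
\]
provided that $C_1$ is large. Choose such a $y'$ as a function of $\xi_t\cap E(W)$. Take a lattice path of length at most $dw+1$ from $y'$ to $K$ whose other vertices all lie in $K^+$, and stop it just before it enters $K$. Its edges neither touch $K$ nor belong to $E(W)$, so their labels are still independent and uniform. They are all at most $t$ with probability at least $\tau^{dw}$, and $\sJ$ again holds. We have proved that
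\begin{equation}\label{eq:J}
\P(\sE(a,b))\leq(2D)^C\,\P(\sE(a,b)\cap\sJ).
\end{equation}
If $D$ is bounded, we instead let $y$ be a neighbour of $a$ with $\|y-b\|_2^2\leq D^2-1$. Then $\sJ$ always holds, so \eqref{eq:J} remains true.

Now suppose that $\sE(a,b)\cap\sJ$ occurs. If $y\in K$ then $\sE(y,b)\cup\sE(a,y)$ occurs. Otherwise, let $uv$ be an edge as in the definition of $\sJ$. Replacing $U_{uv}$ by $0$ leaves $\eta$ unchanged and merges $K_y$ with exactly one of $K_a$ and $K_b$. The new configuration lies in $\sE(y,b)\cup\sE(a,y)$, unless $\sE=\sP_t$, $u\in K_a$, and $K_y$ is green. In that exceptional case the original configuration lies in $\sE(u,v)$. For any event depending on $(\eta,\xi_t)$, the probability that it holds after a given label is replaced by $0$ is at most $1/t$ times its probability. A union bound over $uv$ and \eqref{eq:J} now give \eqref{eq:step}.
\end{proof}

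\begin{corollary}\label{cor:russo}
In the setting of Proposition \ref{prop:surgery}, let $F(t)$ be the probability that $\sD_s$ holds and the cluster of the origin in $\xi_t$ is not green. Then for $\tau\leq t\leq t'\leq4\tau$,
\[
F(t)-F(t')\geq e^{-C(\log\ell)^2}\int_t^{t'}\sum_{|a-b|\leq\ell}\P(\sP_\sigma(a,b))\,d\sigma.
\]
\end{corollary}

\begin{proof}
For an ordered pair of neighbours $(u,v)$, let $\sP'_\sigma(u,v)$ be the event that $\sP_\sigma(u,v)$ holds after $U_{uv}$ is replaced by $1$. This event contains $\sP_\sigma(u,v)$ and is independent of $U_{uv}$. Consider the event that $U_{uv}\in(t,t']$ and that $\sP'_\sigma(u,v)$ holds at $\sigma=U_{uv}$. Its probability is at least $\int_t^{t'}\P(\sP_\sigma(u,v))\,d\sigma$. On this event $\sD_s$ holds, and $U_{uv}$ is the first time at which the cluster of the origin is green. These events are therefore almost surely disjoint for different $(u,v)$, and their total probability is at most $F(t)-F(t')$. To conclude, sum Proposition \ref{prop:surgery} over $a$ and $b$, noting that each pair $(u,v)$ appears at most $C\ell^{2d}$ times.
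\end{proof}

\section{Analysis of the sprinkled loop model}

\subsection{Large clusters are not rare}\label{subsec:large}

We use the inequality of O'Donnell, Saks, Schramm, and Servedio \cite{OSSS}. Let $f$ be a $\{0,1\}$-valued function of finitely many independent random variables, and suppose that $f$ is computed by a randomized algorithm that queries the $z$th variable with probability $\delta_z$. The inequality states that
\begin{equation}\label{eq:OSSS}
\operatorname{Var}(f)\leq\sum_z\delta_zI_z,
\end{equation}
where $I_z$ is the probability that resampling the $z$th variable changes $f$. We apply it with the algorithm of Duminil-Copin, Raoufi, and Tassion \cite{DRT}. The loss in Proposition \ref{prop:surgery} prevents this from yielding percolation directly, but it does give the following bound.

\begin{prop}\label{prop:large}
Assume \eqref{eq:F}. Then $\theta_m(2\tau)\geq m^{-o(1)}$ as $m\to\infty$.
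\end{prop}

\begin{proof}
Let $n$ be large, let $\ell=\ell(n)$, and let $t\in[\tau,2\tau]$. Take $\tilde\eta$ from Lemma \ref{lem:approx}, adjoin to each $Y_x$ the labels of the edges whose smaller endpoint is $x$, and let $\tilde\xi_t=\tilde\eta\cup\{e:U_e\leq t\}$. The restriction of $\tilde\xi_t$ to $\Lambda_n$ is a function of $(Y_z)_{z\in\Lambda_{n+\ell}}$. Its law is within a negligible total variation distance of that of the restriction of $\xi_t$. Let $f$ indicate that $\tilde\xi_t$ connects the origin to $\partial\Lambda_n$, and let $S_n(t)=\sum_{j=0}^n\theta_j(t)\geq1$.

To compute $f$, choose $k$ uniformly from $\{1,\ldots,n\}$ and explore the clusters of $\partial\Lambda_k$ inside $\Lambda_n$, querying the variables needed to determine each edge that is examined. The variable $Y_z$ is queried only if some $x\in\Lambda_\ell(z)\cap\Lambda_n$ is connected to $\partial\Lambda_k$ inside $\Lambda_n$. In $\xi_t$, a given $x$ has this property with probability at most $\theta_{|k-|x||}(t)$. Hence $\delta_z\leq C\ell^dS_n(t)/n$.

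If resampling $Y_z$ changes $f$, then in one of the two configurations both the origin and $\partial\Lambda_n$ are connected to $\Lambda_\ell(z)$ inside $\Lambda_n$, but not to each other. Define $\sP_t$ using $s=0$ and $\cG=\partial\Lambda_n$. Up to a negligible additive error,
\[
\sum_zI_z\leq2\sum_z\sum_{a,b\in\Lambda_\ell(z)}\P(\sP_t(a,b))\leq n^{o(1)}\sum_{u\sim v}\P(\sP_t(u,v))\leq n^{o(1)}\theta_n'(t),
\]
by Proposition \ref{prop:surgery} and Russo's formula. For large $n$ we have $cn^{1-d}\leq\theta_n(t)\leq1/2$, by Lemma \ref{lem:polynomial} and \eqref{eq:F}. The negligible errors can thus be absorbed, and \eqref{eq:OSSS} gives
\[
\frac{d}{dt}\log\theta_n(t)\geq\frac{n^{1-o(1)}}{S_n(t)}\geq\frac{n^{1-o(1)}}{S_n(2\tau)}.
\]
The integral of the left side over $[\tau,2\tau]$ is at most $C\log n$, so $S_n(2\tau)\geq n^{1-o(1)}$. Since $S_n\leq m+n\theta_m$, the result follows on taking $n=m^2$.
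\end{proof}

\subsection{Long paths are connected to the ghost field}\label{subsec:accretion}

We now show that a long path touches many large open sets. We do this by averaging over translations and lattice symmetries, which reduces the question to a deterministic estimate on sumsets. In the next lemma, $+$ denotes the Minkowski sum of sets of vertices.

\begin{lemma}\label{lem:sumset}
Let $K\subseteq\Z^d$ be a finite connected set of diameter at least $r$, and let $S\subseteq\Z^d$ be finite and non-empty. There is a signed permutation $g$ of the coordinates such that $|S+gK|\geq cr|S|^{1-1/d}$.
\end{lemma}

\begin{proof}
Let $p:[0,1]\to\R^d$ parametrize a lattice path in $K$ whose displacement $w=p(1)-p(0)$ satisfies $|w|\geq r$. The images of a non-zero vector under the signed permutations span $\R^d$. By compactness of the unit sphere, there are signed permutations $g_1,\ldots,g_d$ with $|\det(g_1w,\ldots,g_dw)|\geq cr^d$.

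Extend $p$ to $\R$ by $p(s+1)=p(s)+w$, and let $\Phi(s_1,\ldots,s_d)=\sum_ig_ip(s_i)$. This continuous map is at bounded distance from a linear isomorphism, so it is surjective by Brouwer's fixed point theorem. The translates of $\Phi([0,1]^d)$ by the lattice generated by the vectors $g_iw$ therefore cover $\R^d$, and $\Phi([0,1]^d)$ has volume at least $cr^d$. Each of its points is within distance $d$ of $g_1K+\cdots+g_dK$, so this sumset has at least $cr^d$ elements. On the other hand, the Pl\"unnecke--Ruzsa inequality for different summands \cite{Ruz} states that
\[
|B_1+\cdots+B_d|\leq|S|\prod_{i=1}^d\frac{|S+B_i|}{|S|}
\]
for all finite non-empty subsets of an abelian group. Taking $B_i=g_iK$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:accretion}
Assume \eqref{eq:F}, and let $\cG$ be a ghost field of density $h=r^{-9/4}$. The probability that $\sD_r$ holds and the cluster of the origin in $\xi_{3\tau}$ is not green is negligible as $r\to\infty$.
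\end{prop}

\begin{proof}
Let $V=\lceil r^{5/2}\rceil$, $\ell=\ell(r)$, and $t\in[2\tau,3\tau]$. Fix a deterministic connected set $K\ni0$ with diameter at least $r$ and $|K|\leq V/(2\ell+1)^d$. Let $K^+$ be the set of vertices within distance $\ell$ of $K$, so that $|K^+|\leq V$. Let $W$ be the set of vertices outside $K^+$ that are within distance $(2d+1)V$ of $K$, and let $B$ be the set of vertices of $W$ adjacent to $K^+$. For $b\in B$, let $C_b$ be the cluster of $b$ in $\xi_t\cap E(W)$, and define
\[
Z=\sum_{b\in B}\min\{|C_b|,V\}.
\]
We first prove that
\begin{equation}\label{eq:Z}
\E Z\geq r^{1/6-o(1)}V,
\end{equation}
uniformly in $K$.

Every finite cluster with at least $V$ vertices can be partitioned into \emph{pieces}, each connected by open edges and of size between $V$ and $(2d+1)V$. Indeed, root a spanning tree, repeatedly cut off a minimal subtree with at least $V$ vertices, and add whatever remains to the last subtree cut off. Choose such a partition uniformly at random, independently for each cluster of $\xi_t$ of size at least $V$. The resulting family of pieces has an automorphism-invariant law. Write $S_x$ for the piece containing $x$, when there is one, and let $N$ be the number of pieces that meet $K$. By translation invariance,
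\[
\E N=\sum_x\E\Bigl[\frac{\mathbf 1(S_x\cap K\neq\emptyset)}{|S_x|};\,|K_x|\geq V\Bigr]=\E\Bigl[\frac{|K-S_0|}{|S_0|};\,|K_0|\geq V\Bigr].
\]
The law of $S_0$ is invariant under the finite group of signed permutations. Averaging over this group and applying Lemma \ref{lem:sumset} and Proposition \ref{prop:large}, we obtain
\[
\E N\geq crV^{-1/d}\,\P(|K_0|\geq V)\geq crV^{-1/3}\theta_V(2\tau)\geq r^{1/6-o(1)}.
\]
If a piece $S$ meets $K$, then each open component of $S\setminus K^+$ lies in $W$, contains a vertex of $B$, and has size at most $(2d+1)V$. All of these components are disjoint, so $(2d+1)Z\geq NV-|K^+|\geq(N-1)V$. This proves \eqref{eq:Z}.

The variable $Z$ depends only on $\xi_t\cap E(W)$, and both $Z$ and $|W|$ are bounded by a fixed power of $r$. By Corollary \ref{cor:fresh}, the estimate \eqref{eq:Z} remains true after conditioning on $\sD_r\cap\{K_0=K\}$. Given $\xi_t$, the ghost fields on $K$ and on $C_b$ are independent. Since $hV\geq1$, concavity shows that $C_b$ contains a green vertex with probability
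\[
1-(1-h)^{|C_b|}\geq\frac{\min\{|C_b|,V\}}{2V}.
\]
Define $\sP_t$ and $F$ with $s=r$. Every $b\in B$ is within distance $\ell+1$ of $K$, so summing over the admissible sets $K$ yields
\[
\sum_{|a-b|\leq\ell+1}\P(\sP_t(a,b))\geq r^{1/6-o(1)}\bigl(F(t)-\eps\bigr),\qquad\text{where }\eps=(1-h)^{V/(2\ell+1)^d}.
\]
Here $\eps$ bounds the probability that $K_0$ is too large to be admissible but is not green. It is negligible because $hV\geq r^{1/4}$.

By Corollary \ref{cor:russo} there is $\kappa=r^{1/6-o(1)}$ such that $F(t)-F(t')\geq\kappa\int_t^{t'}(F(\sigma)-\eps)\,d\sigma$ whenever $2\tau\leq t\leq t'\leq3\tau$. As $F$ is decreasing, taking $t'=t+1/\kappa$ gives $F(t')-\eps\leq(F(t)-\eps)/2$. Therefore $F(3\tau)\leq\eps+2^{-\lfloor\kappa\tau\rfloor}$, which is negligible.
\end{proof}

\subsection{Proof of the main theorems}\label{subsec:mainproof}

The two-ghost estimates enter through the following deterministic observation.

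\begin{lemma}\label{lem:local}
Let $\xi$ and $\xi'$ be configurations that agree outside $E(B)$, and suppose that in each of them at most one green cluster meets $B$. If a vertex $y$ lies in a green cluster of both configurations, then these two clusters contain the same green vertices. In particular, $\xi$ and $\xi'$ induce the same partition of $\cG$.
\end{lemma}

\begin{proof}
A path stopped on first reaching $B$ uses no edge of $E(B)$, so the same vertices are connected to $B$ in both configurations. If $y$ is not among them, then its two clusters are equal. Otherwise, each of the two clusters contains exactly those green vertices that are connected to $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:approx} implies that $\eta$, and hence $\xi_t$, is mixing under translations. The configuration $\xi_t$ is also insertion tolerant for $t>0$, so it has at most one infinite cluster almost surely \cite{BK,GKN}. By ergodicity and monotonicity in $t$, it suffices to show that \eqref{eq:F} leads to a contradiction.

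Assume \eqref{eq:F}, and let $r$ range over large powers of $2$. Take uniform $[0,1]$ variables $(U'_x)_{x\in\Z^d}$, independent of each other and of everything else, and let $\cG_r=\{x:U'_x\leq r^{-9/4}\}$. Then $\cG_{2r}\subseteq\cG_r$, and almost surely each vertex belongs to only finitely many of these sets. At scale $r$, the word green refers to $\cG_r$.

\medskip\noindent\textbf{Step 1: the good event.}
Subdivide $[-100r,100r]^d$ into cubes of side $r$. Call a two-dimensional face of this cubical complex an \emph{$r$-square}. Call an even subgraph of $\Z^d$ that is a union of edges of the complex an \emph{$r$-cycle}. The numbers of $r$-squares and $r$-cycles do not depend on $r$.

For each $r$-cycle $\gamma$ and $r$-square $Q$, list the plaquettes of $Q$ as $P_1,\ldots,P_{r^2}$ and put $\gamma_i=\gamma+P_1+\cdots+P_i$. We call this sequence the \emph{sweep} from $\gamma$ to $\gamma+\partial Q$. Let $B_i$ be the box of radius $\ell(r)+1$ around a corner of $P_i$. Let $\sA_r(t)$ be the event that $\sR_r$ holds and that, for every sweep:
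\begin{enumerate}
\item[(a)] for $1\leq i\leq r^2$, at most one green cluster meets $B_i$ in each of $\xi_t^{\gamma_{i-1}}$ and $\xi_t^{\gamma_i}$;
\item[(b)] for $0\leq i\leq r^2$, every vertex of $\Lambda_{100r}$ whose cluster in $\eta^{\gamma_i}$ has diameter at least $r$ lies in a green cluster of $\xi_t^{\gamma_i}$.
\end{enumerate}
There are $O(r^2)$ configurations involved, and each has the law of the original one by \eqref{eq:invariance}. For $t\in[3\tau,4\tau]$, Proposition \ref{prop:accretion} shows that (b) fails with negligible probability. By Proposition \ref{prop:surgery} and automorphism invariance, (a) fails with probability at most $r^{2+o(1)}\P(\sT_t(u,v))$, where $u,v$ is any pair of neighbours. Lemma \ref{lem:twoghost} now gives
\[
\int_{3\tau}^{4\tau}\P(\sA_r(t)^c)\,dt\leq r^{2-9/4+o(1)}=r^{-1/4+o(1)}.
\]
This is summable over powers of $2$. By Fubini and Borel--Cantelli, there is $t\in[3\tau,4\tau]$ such that almost surely $\sA_r(t)$ holds for all sufficiently large $r$, say for $r\geq r_0$. Fix this $t$ and such a realization. The rest of the proof is deterministic.

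\medskip\noindent\textbf{Step 2: assigning a cluster to a vertex of $\pi$.}
Let $r\geq r_0$. On $\sR_r$, the $i$th step of a sweep changes only edges of $E(B_i)$. Every $r$-cycle is a sum of boundaries of $r$-squares. Hence (a) and Lemma \ref{lem:local} show that
\begin{equation}\label{eq:partition}
\text{$\xi_t^\gamma$ and $\xi_t$ induce the same partition of $\cG_r$, for every $r$-cycle $\gamma$.}
\end{equation}

Let $y\in A_r$ be a vertex of the infinite path $\pi\subseteq\eta^*$. Call an $r$-cycle \emph{$r$-adapted to $y$} if it agrees with $\Gamma$ on $E(\Lambda_{3r}(y))$. Such cycles exist by \eqref{eq:charts}. Let $\pi_y$ be the part of $\pi$ from $y$ until it next reaches $\partial\Lambda_r(y)$. If $\gamma$ is $r$-adapted to $y$, then $\pi_y\subseteq\eta^\gamma$ by \eqref{eq:agree}, so the cluster of $y$ in $\xi_t^\gamma$ is green by (b). By \eqref{eq:partition}, its green vertices are exactly the green vertices of some cluster of $\xi_t$. We call this cluster $C_r(y)$.

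We claim that $C_r(y)$ does not depend on the choice of $\gamma$. Let $\gamma'$ also be $r$-adapted to $y$, and choose $y_0\in r\Z^d$ with $|y-y_0|\leq r/2$. Let $X$ be the subcomplex obtained by removing the open box $y_0+(-3r,3r)^d$. An edge of the complex that meets this open box has an endpoint within distance $2r$ of $y_0$, and so contains a lattice edge of $E(\Lambda_{3r}(y))$. It follows that $\gamma+\gamma'$ is a cycle in $X$. Now $X$ is homotopy equivalent to the sphere $S^{d-1}$, which is simply connected because $d\geq3$. Thus $\gamma+\gamma'$ is a sum of boundaries of $r$-squares of $X$.

These squares are at distance at least $5r/2$ from $y$, so sweeping them in turn takes $\gamma$ to $\gamma'$ without altering any edge in $\Lambda_r(y)$. The path $\pi_y$ is present throughout, and by (b) the cluster of $y$ stays green. By (a) and Lemma \ref{lem:local}, its set of green vertices never changes. This proves the claim.

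\medskip\noindent\textbf{Step 3: the assigned cluster is constant along $\pi$.}
Let $y\in A_r$ be a vertex of $\pi$, and use \eqref{eq:charts} to choose $\gamma\in\{\emptyset,\square_r\}$ that agrees with $\Gamma$ on $E(\Lambda_{6r}(y))$.

If the next vertex $y'$ of $\pi$ is also in $A_r$, then $\gamma$ is $r$-adapted to both vertices, and the edge $yy'$ belongs to $\eta^\gamma$. Hence $C_r(y)=C_r(y')$.

If $y\in A_r\cap A_{2r}$, then $\gamma$ is also a $2r$-cycle and is $2r$-adapted to $y$. The cluster of $y$ in $\xi_t^\gamma$ then contains a vertex $g\in\cG_{2r}\subseteq\cG_r$. Both $C_r(y)$ and $C_{2r}(y)$ are the cluster of $g$ in $\xi_t$, so they are equal.

After its last visit to $\Lambda_{10r_0}$, each edge of $\pi$ has both endpoints in a single annulus $A_r$ with $r\geq r_0$. The two preceding paragraphs show that all vertices in this part of $\pi$ are assigned the same cluster of $\xi_t$. Since $\pi$ visits $A_r$ for all large $r$, this cluster meets $\cG_r$ for all large $r$. It is therefore infinite, which contradicts \eqref{eq:F}.
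\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
For $\beta>\beta_c$, apply Theorem \ref{thm:main} with $t=1-1/\cosh\beta$. For $\beta\leq\beta_c$, the set of edges carrying positive current is stochastically dominated by the FK-Ising model \cite{LW}, which has no infinite cluster \cite{ADS}.
\end{proof}

\section{Closing remarks and open problems}

\subsection{The loop $O(1)$ model without sprinkling}

Theorem \ref{thm:main} does not show that $\eta$ itself percolates. The sprinkling is used in Lemma \ref{lem:twoghost}, in the surgery, and in both differential inequalities. One might try to use the plaquettes of $\eta$ in place of the independent edges, but this would need a version of Proposition \ref{prop:surgery} in which every modification preserves parity. The following question, considered in \cite{HKK}, is not settled here.

\begin{question}
Let $d\geq3$. Does the loop $O(1)$ model on $\Z^d$ have an infinite cluster for every $\beta>\beta_c$?
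\end{question}

\subsection{Quantitative bounds}

Because the proof is by contradiction, it gives no lower bound on the density of the infinite cluster. The coupling of \cite{LW} bounds this density from above by the spontaneous magnetization.

\begin{question}
Is the density of the infinite cluster of the random current bounded below by a power of $\beta-\beta_c$ as $\beta\downarrow\beta_c$?
\end{question}

\subsection{Other graphs}

Besides Theorem \ref{thm:FK} and the symmetries of the lattice, the proof uses two geometric features of $\Z^d$ for $d\geq3$. A square of side $r$ is filled by far fewer plaquettes than there are vertices in a box of side $r$, and the complement of a box is simply connected. A different argument would be needed on graphs that lack these features.

\begin{question}
On which infinite transitive graphs does the wired sourceless random current percolate for every $\beta>\beta_c$?
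\end{question}

\end{document}
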